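\documentclass[10pt,a4paper]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\title[Randomly forced inhomogeneous 2D Navier--Stokes equations]{Inhomogeneous 2D Navier--Stokes equations with random forcing: Exponential mixing of the density and unique ergodicity}
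\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behaviour of the inhomogeneous incompressible Navier--Stokes equations on the two-dimensional torus under non-degenerate random kicks. The viscosity and the size of the kicks are arbitrary, and the initial density is any bounded function, with vacuum allowed. Almost surely, the density converges to its mean exponentially fast in $H^{-1}$, although it does not diffuse and acts back on the flow. The system has exactly one stationary measure, that of the homogeneous equations, and it attracts all solutions at an exponential rate. The mixing of the density survives weak perturbations of the law of the force. It therefore holds for an open and dense set of statistically homogeneous laws, some of which excite only finitely many modes. In particular, the boundary of a density patch lengthens exponentially.
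\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notion of solution and main result}

We study the forced \emph{inhomogeneous incompressible Navier--Stokes equations}
\begin{equation}\label{eq:ins}
\begin{cases}
\partial_t(\rho u)+\dive(\rho u\otimes u)-\nu\Delta u+\nabla P=\rho f,\\
\partial_t\rho+\dive(\rho u)=0,\qquad \dive u=0,\\
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0)
\end{cases}
\end{equation}
on $\T^2=(\R/2\pi\mathbb Z)^2$, equipped with the normalized Lebesgue measure. Here $\rho\ge0$ is the density, $u$ the velocity, $P$ the pressure, $\nu>0$ the viscosity and $f$ a force per unit mass. If $f=0$, the momentum $\int\rho u$ is conserved, and regular solutions satisfy
\begin{equation}\label{eq:energy}
\frac12\norm{\sqrt\rho u(t)}_2^2+\nu\int_0^t\norm{\nabla u}_2^2\dd s=\frac12\norm{\sqrt{\rho_0}u_0}_2^2 .
\end{equation}
We fix any $\rho^*\ge1$ and consider data with
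\begin{equation}\label{eq:data}
0\le\rho_0\le\rho^*,\qquad\int\rho_0=1,\qquad u_0\in H^1_\sigma(\T^2),\qquad\int\rho_0u_0=0,
\end{equation}
where the index $\sigma$ means divergence-free. Normalizing the mass only changes $\nu$. The density patches $\rho_0=\mathbf 1_D/|D|$ of Lions \cite{Lions} are admissible.

\begin{definition}[Strong solution]\label{def:strong}
A distributional solution of \eqref{eq:ins} with $f=0$ is \emph{strong} if $0\le\rho\le\rho^*$, if \eqref{eq:energy} holds, and if for all $T>0$
\begin{equation}\label{eq:strong}
\sup_{0<t\le T}\norm{u(t)}_{H^1}^2+\int_0^T\Big(\norm{\nabla^2u}_2^2+t\norm{\partial_tu}_{H^1}^2+t\norm{\nabla^2u}_4^2\Big)\dd t<\infty .
\end{equation}
\end{definition}

We rely on the following result of Danchin and Mucha, see Theorem 2.1 and the a priori estimates in Section 3 of \cite{DM}.

\begin{theorem}[Well-posedness without force]\label{thm:DM}
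For data satisfying \eqref{eq:data} there is a unique global strong solution. The quantity \eqref{eq:strong} is bounded in terms of $T$, $\nu$, $\rho^*$ and an upper bound for $\norm{u_0}_{H^1}$.
\end{theorem}

By this theorem, and by the uniqueness results for weak solutions in \cite{HSWZ,Sk}, the equations define a dynamical system. The next question is how its trajectories behave for large times. Without a force the fluid comes to rest and the density freezes. Under sustained stirring the answer is not obvious. No $L^p$ norm of $\rho$ decays, and heavy and light fluid respond differently to the same pressure gradient, so they might remain segregated forever. We show that they do not.

We use the classical model of random kicks \cite{KS}. Fix any $\kappa>0$ and let
\[
\cK=\Big\{\eta\in H^1_\sigma(\T^2):\ \int\eta=0,\ \norm\eta_{H^1}\le\kappa\Big\}
\]
carry the $L^2$ metric, for which it is compact. Let $\mathscr P(\cK)$ be the set of probability measures on $\cK$ with the weak topology. Given independent $\eta_1,\eta_2,\dots$ with law $\cL\in\mathscr P(\cK)$, the pair $(\rho,u)$ is the strong solution of the unforced system between integer times, and
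\begin{equation}\label{eq:kick}
u(n)=u(n-)+\eta_n-\int\rho(n)\eta_n,\qquad n=1,2,\dots
\end{equation}
The last term keeps us in the frame of the centre of mass, see Remark \ref{rem:frame}. The sequence $(\rho(n),u(n))$ is a Markov chain on the set of pairs satisfying \eqref{eq:data}.

Let $\mathbb Z^2_+$ contain exactly one of $\pm k$ for each $k\ne0$. We expand mean-free, divergence-free fields as
\[
\eta=\sum_{k\in\mathbb Z^2_+}\operatorname{Re}\big(\hat\eta_ke^{ik\cdot x}\big)\frac{k^\perp}{|k|},\qquad\hat\eta_k\in\mathbb C .
\]

\begin{definition}[Non-degenerate law]\label{def:nondeg}
A law $\cL\in\mathscr P(\cK)$ is \emph{homogeneous} if it is invariant under translations of $\T^2$. It is \emph{non-degenerate} if it is homogeneous and $\cL\ge\eps_0\mathcal N$ for some $\eps_0>0$, where $\mathcal N$ is the law of a field with $\hat\eta_k=b_k\xi_k$ such that:
\begin{enumerate}[label=(\roman*)]
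\item $b_k>0$, $\sum|k|^2b_k^2<\infty$ and $|k|^{-1}\log b_k\to0$ as $|k|\to\infty$;
\item the $\xi_k$ are independent with density $p(|\xi|)$ on $\mathbb C$, where $p$ is bounded, nonincreasing and vanishes on $(1,\infty)$.
\end{enumerate}
\end{definition}

For example, $\cL=\mathcal N$ with $b_k=b\,e^{-\sqrt{|k|}}$ and $\xi_k$ uniform in the unit disc gives smooth kicks of any amplitude. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\nu,\kappa>0$ and $\rho^*\ge1$, and let $\cL_0$ be non-degenerate. There are a neighbourhood $\mathcal U$ of $\cL_0$ in $\mathscr P(\cK)$ and constants $C,\gamma>0$ such that the following holds for all $\cL\in\mathcal U$ and all data satisfying \eqref{eq:data}.
\begin{enumerate}[label=(\roman*)]
\item The density is mixed exponentially fast:
\begin{equation}\label{eq:main}
\E\Big[\sup_{t\ge0}e^{\gamma t}\norm{\rho(t)-1}_{H^{-1}}^2\Big]\le C\big(1+\norm{\sqrt{\rho_0}u_0}_2\big).
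\end{equation}
\item Every stationary measure of the chain is concentrated on $\{\rho\equiv1\}$.
\item If $\cL=\cL_0$, the chain has exactly one stationary measure. It equals $\delta_1\otimes\mu$, where $\mu$ is the stationary measure of the kicked homogeneous Navier--Stokes equations. For every $1$-Lipschitz $G\colon L^2\to[-1,1]$,
\[
\Big|\E\,G(u(n))-\int G\dd\mu\Big|\le C\big(1+\norm{\sqrt{\rho_0}u_0}_2\big)e^{-\gamma n}.
\]
\item If $\rho_0$ is not constant, then almost surely there is $c>0$ such that the total variation of $\rho(t)$ is at least $ce^{\gamma t/2}$ for all $t\ge0$. In particular, the perimeter of a density patch grows at least exponentially.
\end{enumerate}
\end{theorem}

Faster than exponential decay is impossible in \eqref{eq:main}, because $\int_0^t\norm{\nabla u}_\infty\dd s$ grows at most linearly. Since the right-hand side involves only the energy, the theorem applies equally to Leray--Hopf solutions that are strong for positive times.

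\begin{remark}[The class of forces]\label{rem:open}
If $\cL$ is homogeneous and $\mathcal N$ is carried by $\cK$, then $(1-\eps)\cL+\eps\mathcal N$ is non-degenerate. Hence (i), (ii) and (iv) hold for an \emph{open and dense} set of homogeneous laws. They hold for the truncation of $\mathcal N$ to $|k|\le N$ when $N$ is large, and also for suitable laws with finite support. We do not treat white-in-time noise, and the proof gives no explicit values for $\gamma$ or $N$.
\end{remark}

\begin{remark}[The frame]\label{rem:frame}
Suppose the last term in \eqref{eq:kick} is omitted, and put $X(t)=\int_0^t\int\rho u$. Then $(\rho,u-X')(t,x+X(t))$ obeys \eqref{eq:kick} with the kicks $\eta_n(\cdot+X(n))$. If $\cL$ is homogeneous, these are again independent with law $\cL$. So in this case (i) and (iv) also hold in the laboratory frame.
\end{remark}

\subsection{Literature overview}

Global weak solutions of \eqref{eq:ins} go back to Kazhikhov, Simon and Lions, see \cite{Lions}. For bounded densities and $H^1$ velocities, uniqueness in the presence of vacuum is due to Danchin and Mucha \cite{DM}. In the plane, Hao, Shao, Wei and Zhang \cite{HSWZ} reached $L^2$ velocities away from vacuum. \v Skondri\'c \cite{Sk} added stability and energy conservation for all Leray--Hopf solutions, using the relative energy method of \cite{CSV}. Density patches with rough velocities are treated in \cite{SV,Vi}. For random forces, martingale solutions are known to exist, see \cite{CWW} and the references there. We know of no earlier result that identifies the stationary measures of \eqref{eq:ins} or shows that the density is mixed by a random force.

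For constant density, unique ergodicity is well understood. We refer to \cite{KS} for kicks and to \cite{HM} for degenerate white noise. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP1,BBP2} proved that a \emph{passive} scalar is mixed exponentially by the stochastic Navier--Stokes equations, and Cooperman and Rowan \cite{CR} extended this to noise on finitely many modes. Random flows that are prescribed from the outset are studied in \cite{DKK,BCG}.

\subsection{Passive vs.\ active scalars}

The usual mixing estimate for a passive scalar $\theta$ reads $\norm{\theta(t)}_{H^{-1}}\le De^{-\gamma t}\norm{\theta(0)}_{H^1}$ with a random constant $D$. It is of little use for the density. The feedback $(\rho-1)(\partial_tu+u\cdot\nabla u)$ is at best small in a weak norm, since $\norm{\rho-1}_\infty$ is conserved. Its effect on particle paths is amplified exponentially, so a comparison with the passive problem has to be restarted after a bounded time. But the estimate cannot be restarted, because $\norm{\theta(t)}_{H^1}$ grows.

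What one needs is decay in mean square with the \emph{same} norm $H^{-s}$ on both sides. For passive scalars, such estimates were found by Coti Zelati, Drivas and Gvalani \cite{CDG} for the Kraichnan model, and by Bedrossian, Flynn and Punshon-Smith \cite{BFP} for more general random flows. They, and DeWitt and Dolgopyat \cite{DD}, split a transfer operator into a high-frequency part governed by the expansion of covectors and a compact remainder. We borrow this idea. We recast it as an operator inequality on $L^2$ that is stable under $C^1$ perturbations of the flow, and so applies to an active scalar once that scalar is weakly small. A separate argument, specific to \eqref{eq:ins}, brings densities of arbitrary contrast into this regime.

\subsection{Outline of the paper}
Section \ref{sec:strategy} states the three propositions on which the proof rests. Section \ref{sec:transport} contains the deterministic estimates, and Section \ref{sec:proof} the proof of Theorem \ref{thm:main}. Standard tools are collected in the appendix.

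\section{Strategy of proof}\label{sec:strategy}

Let $H$ be the space of mean-free functions in $L^2(\T^2;\mathbb C)$. We put $\Lambda=(-\Delta)^{1/2}$ and $\norm\theta_{H^{-s}}=\norm{\Lambda^{-s}\theta}_2$. Let $\mathcal G$ be the group of those $C^1$ diffeomorphisms of $\T^2$ that are $C^1$ limits of smooth diffeomorphisms with Jacobian $1$. For $\Phi\in\mathcal G$ we set
\[
T_\Phi\theta=\theta\circ\Phi^{-1},\qquad\ell(\Phi)=\log\norm{D\Phi}_\infty ,
\]
where matrices carry the operator norm. Then $T_\Phi$ is unitary on $H$, and $\ell(\Phi^{-1})=\ell(\Phi)$.

\subsection{A compact phase space}

A \emph{state} is a pair $z=(\rho,u)$ satisfying \eqref{eq:data}. We use the metric
\[
d(z,z')=\norm{\rho-\rho'}_{H^{-1}}+\norm{u-u'}_2 .
\]
Let $\Phi_z$ be the time-one flow map of the unforced solution with data $z$. Write one step of the chain as $z_{n+1}=\mathcal S(z_n,\eta_{n+1})$, where $z_n=(\rho_n,u_n)$, and put $\Phi^n=\Phi_{z_{n-1}}\circ\dots\circ\Phi_{z_0}$. Then
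\begin{equation}\label{eq:transport}
\rho_n-1=T_{\Phi^n}(\rho_0-1).
\end{equation}

\begin{proposition}\label{prop:phase}
There is a compact, translation-invariant set $\cX$ of states, with velocities bounded in $H^1$ and with $\{1\}\times\cK\subset\cX$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\mathcal S$ maps $\cX\times\cK$ continuously into $\cX$, and every trajectory satisfies $z_n\in\cX$ for $n\ge C\log(2+\norm{\sqrt{\rho_0}u_0}_2)$;
\item $z\mapsto\Phi_z$ is continuous from $\cX$ to $\mathcal G$, and there is $\ell_0$ such that $\int_0^1\norm{\nabla u}_\infty\dd t\le\ell_0$ for all data in $\cX$.
\end{enumerate}
\end{proposition}

The set $\cX_1=\cX\cap\{\rho\equiv1\}$ is invariant. On it the chain is the kicked homogeneous equation.

\subsection{A positive commutator}

The quadratic form of $\log\Lambda$ measures the mean logarithmic frequency of a function. It was used as a measure of mixing by L\'eger \cite{Leger}. Its increment under $\Phi$ is
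\[
B(\Phi)=T_\Phi^*(\log\Lambda)T_\Phi-\log\Lambda .
\]
We shall see that $B(\Phi)$ is a bounded self-adjoint operator on $H$, that it depends norm-continuously on $\Phi\in\mathcal G$, and that $-2B(\Phi)$ is the first-order term of $\norm{T_\Phi\theta}_{H^{-s}}^2/\norm\theta^2_{H^{-s}}$ in $s$. The key estimate says that, on average, \emph{every} function moves to higher frequencies.

\begin{proposition}\label{prop:mourre}
Let $\cL=\cL_0$. There is $n_*\ge1$ such that $\E_zB(\Phi^{n_*})\ge2$, as operators on $H$, for all $z\in\cX_1$.
\end{proposition}

The proof follows the pattern of Mourre's method in scattering theory \cite{Mourre}. Furstenberg's theorem gives positivity up to a compact error. A time average removes the error, as in the RAGE theorem, which entered the study of mixing in \cite{CKRZ}.

Because the proposition is an inequality between operators, it persists for states near $\cX_1$ and for laws near $\cL_0$. It may then be applied to the particular vector built from $\rho_0-1$, even though the flow depends on this vector.

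\subsection{Densities of large contrast}

It remains to reach a neighbourhood of $\cX_1$.

\begin{proposition}\label{prop:reach}
For every $z_0\in\cX$ and $\delta>0$ there are $n\ge0$ and $\eta_1,\dots,\eta_n\in\supp\cL_0$ such that $\norm{\rho_n-1}_{H^{-1}}<\delta$.
\end{proposition}

A small kick, followed by a long pause, displaces the fluid by the solution of a Stokes problem. These displacements depend on $\rho$, but they are dense in $L^2(\rho\dd x)$ among divergence-free fields, up to translations. An invariance argument in the spirit of Nagumo and Brezis \cite{Brezis} then shows that any smooth stirring can be imitated.

\section{Some transport theory}\label{sec:section3}\label{sec:transport}

\subsection{Stability of strong solutions}

In this subsection $f=0$, and constants depend only on $\nu$, $\rho^*$ and a bound for the initial velocities in $H^1$. For $\rho$ as in \eqref{eq:data}, Poincar\'e's inequality gives
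\begin{equation}\label{eq:poincare}
\norm w_{H^1}\le C\Big(\norm{\nabla w}_2+\Big|\int\rho w\Big|\Big),\qquad\int\rho\Big|w-\int\rho w\Big|^2\le\rho^*\norm{\nabla w}_2^2 .
\end{equation}
Hence \eqref{eq:energy} implies, with $a=\nu/\rho^*$,
\begin{equation}\label{eq:decay}
\norm{\sqrt\rho u(t)}_2^2+2\nu\int_t^\infty\norm{\nabla u}_2^2\dd s\le2e^{-2at}\norm{\sqrt{\rho_0}u_0}_2^2,\qquad
\norm{\sqrt\rho u(t)}_2\le e^{-at}\norm{\sqrt{\rho_0}u_0}_2 .
\end{equation}
Write $\dot u=\partial_tu+u\cdot\nabla u$. We have
\[
\norm{\nabla^2u}_3\le t^{-1/3}\norm{\nabla^2u}_2^{1/3}\big(t^{1/2}\norm{\nabla^2u}_4\big)^{2/3},\qquad
\norm{u\cdot\nabla u}_{H^1}\le C\norm u_{H^1}\norm u_{W^{2,4}} .
\]
Therefore Theorem \ref{thm:DM} yields
\begin{equation}\label{eq:lip}
\int_0^1\big(\norm u_{W^{2,3}}+t\norm{\dot u}_{H^1}^2\big)\dd t\le C .
\end{equation}
In particular $u\in L^1(0,1;C^{1,1/3})$. Its flow lies in $\mathcal G$, as one sees by mollifying $u$, and it transports $\rho$.

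The next lemma adapts the $W^{-1,4}$ argument of \cite{CSV,Sk} to different initial densities and to vacuum.

\begin{lemma}\label{lem:stab}
Let $(\rho,u)$ and $(\varrho,v)$ be strong solutions whose data are states at distance $\eps$. Then
\[
\sup_{t\le1}\norm{\rho-\varrho}_{H^{-1}}+\norm{u(1)-v(1)}_{H^1}+\norm{u-v}_{L^2(0,1;H^1)}\le C\eps^{1/8}.
\]
\end{lemma}

\begin{proof}
We may assume $0<\eps\le1$. Put $\delta\rho=\rho-\varrho$, $\delta u=u-v$, $\tau=\frac12\eps^{1/2}$ and
\[
N(t)=\sup\Big\{\int\delta\rho(t)\,\phi:\ \norm{\nabla\phi}_{4/3}\le1\Big\}\ge\norm{\delta\rho(t)}_{H^{-1}} .
\]
The field $\nabla\Delta^{-1}\delta\rho(0)$ is bounded in $L^\infty$ and has $L^2$ norm at most $\eps$, so $N(0)\le C\tau$. We test
\[
\partial_t\delta\rho+\dive(\delta\rho\,v)=-\dive(\rho\,\delta u)
\]
with functions transported by $v$. By \eqref{eq:lip},
\begin{equation}\label{eq:N}
N(t)\le C\tau+C\int_0^t\norm{\delta u}_4\dd s .
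\end{equation}
In particular, $N\le C\tau$ on $[0,\tau]$.

Testing the momentum equation with $u_0$ and the mass equation with $|u_0|^2$, we see that $\int\rho u(\tau)\cdot u_0$ and $\int\rho(\tau)|u_0|^2$ both equal $\int\rho_0|u_0|^2+O(\tau)$. With \eqref{eq:energy} this gives $\int\rho(\tau)|u(\tau)-u_0|^2\le C\tau$. Likewise $\int\varrho(\tau)|v(\tau)-v_0|^2\le C\tau$, and replacing $\varrho$ by $\rho$ here costs at most $CN(\tau)$. Hence $\norm{\sqrt\rho\,\delta u(\tau)}_2^2\le C\tau$.

On $[\tau,1]$ we multiply
\[
\rho(\partial_t\delta u+u\cdot\nabla\delta u)-\nu\Delta\delta u+\nabla\delta P=-\delta\rho\,\dot v-\rho\,\delta u\cdot\nabla v
\]
by $\delta u$ and obtain
\[
\frac12\frac{\mathrm d}{\mathrm dt}\norm{\sqrt\rho\,\delta u}_2^2+\nu\norm{\nabla\delta u}_2^2\le CN\norm{\dot v}_{H^1}\norm{\delta u}_{H^1}+\norm{\nabla v}_\infty\norm{\sqrt\rho\,\delta u}_2^2 .
\]
Let $Y(t)=\norm{\sqrt\rho\,\delta u(t)}_2^2+c\int_\tau^t\norm{\delta u}_{H^1}^2\dd s$ with a small $c>0$. By \eqref{eq:N}, $N(t)^2\le Ct(\tau+Y(t))$ for $t\ge\tau$. Using \eqref{eq:poincare} and Young's inequality, we find
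\[
Y'\le C\big(1+\norm{\nabla v}_\infty+t\norm{\dot v}_{H^1}^2\big)(\tau+Y).
\]
Gr\"onwall's lemma and \eqref{eq:lip} give $Y\le C\tau$. Thus $\sup N^2+\norm{\delta u}^2_{L^2(0,1;H^1)}\le C\tau$. Finally, $\delta u$ is bounded in $H^1(\frac12,1;H^1)$, so interpolation in time gives $\norm{\delta u(1)}_{H^1}^2\le C\tau^{1/2}$.
\end{proof}

\subsection{The phase space and the flow}

\begin{proof}[Proof of Proposition \ref{prop:phase}]
Let $e_n=\norm{\sqrt{\rho_n}u_n}_2$. By \eqref{eq:decay} and \eqref{eq:kick},
\[
e_{n+1}\le e^{-a}e_n+\sqrt{\rho^*}\kappa .
\]
With $E=2\sqrt{\rho^*}\kappa/(1-e^{-a})$, the condition $e_n\le E$ is therefore invariant, and it holds after a time $C\log(2+e_0)$.

If $e_n\le E$, then by \eqref{eq:energy} and \eqref{eq:poincare} there is $t\in(n,n+1)$ at which $\norm{u(t)}_{H^1}$ is bounded in terms of $E,\nu,\rho^*$. Restarting from $t$ with Theorem \ref{thm:DM}, we get $\norm{u_{n+1}}_{H^1}\le R$ for some $R=R(\nu,\rho^*,\kappa)\ge\kappa$. Define
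\[
\cX=\{(\rho,u)\text{ state}:\ \norm{\sqrt\rho u}_2\le E,\ \norm u_{H^1}\le R\}.
\]
On bounded sets of densities, $H^{-1}$ convergence is weak-$*$ convergence. So $\int\rho u$ and $\int\rho|u|^2$ are continuous, and $\cX$ is compact. Continuity of $\mathcal S$ follows from Lemma \ref{lem:stab}.

The inequality $\norm{\nabla w}_\infty\le C\norm w_{H^1}^{1/4}\norm w_{W^{2,3}}^{3/4}$, Lemma \ref{lem:stab} and \eqref{eq:lip} show that $u\in L^1(0,1;C^1)$ depends continuously on the data. Since the velocities are bounded in $L^1(0,1;C^{1,1/3})$, Gr\"onwall's lemma gives (ii).
\end{proof}

\subsection{The logarithmic frequency}

Let $\mathfrak A$ be the norm closure of the classical pseudodifferential operators of order zero, and let $\sigma$ be the symbol map, see Theorem \ref{thm:symbol}. Operators on $H$ are extended by zero on the constants.

\begin{lemma}\label{lem:B}
For $\Phi\in\mathcal G$ there is a bounded self-adjoint operator $B(\Phi)$ on $H$, equal to $T_\Phi^*(\log\Lambda)T_\Phi-\log\Lambda$ for smooth $\Phi$, with the following properties.
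\begin{enumerate}[label=(\roman*)]
\item For $0\le s\le1$, $\norm{T_\Phi\theta}_{H^{-s}}\le e^{s\ell(\Phi)}\norm\theta_{H^{-s}}$. For $0\le s\le\frac12$ and $g=\Lambda^{-s}\theta$,
\[
\norm{T_\Phi\theta}_{H^{-s}}^2\le\norm g_2^2-2s\langle B(\Phi)g,g\rangle+C_1e^{2\ell(\Phi)}s^2\norm g_2^2 ,
\]
with an absolute constant $C_1$.
\item $B(\Psi\circ\Phi)=T_\Phi^*B(\Psi)T_\Phi+B(\Phi)$.
\item $\norm{B(\Phi)}\le\ell(\Phi)$, and $B$ is norm-continuous on $\mathcal G$.
\item $B(\Phi)\in\mathfrak A$, and $\sigma(B(\Phi))(x,\xi)=\log|D\Phi(x)^{-\top}\xi|$ for $|\xi|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $T=T_\Phi$, $\ell=\ell(\Phi)$ and $F_\Phi(\zeta)=\Lambda^\zeta T\Lambda^{-\zeta}$. For imaginary $\zeta$ this operator is unitary. For $\operatorname{Re}\zeta=1$ its norm is at most $e^\ell$ by the chain rule, and the same holds for $\operatorname{Re}\zeta=-1$ by duality. Its matrix elements between trigonometric polynomials are entire and bounded on vertical strips. By the three lines theorem, $F_\Phi$ is holomorphic on $|\operatorname{Re}\zeta|<1$ with
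\[
\norm{F_\Phi(\zeta)}\le e^{\ell|\operatorname{Re}\zeta|}.
\]
Define $B(\Phi)=T^*F_\Phi'(0)$. Differentiating $F_\Phi(i\tau)^*F_\Phi(i\tau)=I$ at $\tau=0$ shows that $B(\Phi)$ is self-adjoint. By Cauchy's estimates, for real $|s|\le\frac12$,
\begin{equation}\label{eq:expand}
\norm{F_\Phi(s)g}_2^2=\norm g_2^2+2s\langle B(\Phi)g,g\rangle+O(e^{2\ell}s^2)\norm g_2^2 .
\end{equation}
Since $\Lambda^{-s}T\theta=F_\Phi(-s)g$, we obtain (i). Differentiating $F_{\Psi\circ\Phi}=F_\Psi F_\Phi$ gives (ii).

Compare \eqref{eq:expand} with $\norm{F_\Phi(s)}\le e^{\ell|s|}$ as $s\to0^\pm$. This gives $\norm{B(\Phi)}\le\ell$. By (ii),
\[
\norm{B(\Phi')-B(\Phi)}\le\ell(\Phi'\circ\Phi^{-1}),
\]
which tends to zero as $\Phi'\to\Phi$ in $C^1$. This proves (iii).

The operator $\log\Lambda$ is pseudodifferential of order $\frac12$, say, with symbol $\log|\xi|$ for large $\xi$. If $\Phi$ is smooth, the change of variables formula \cite[Theorem 18.1.17]{Hormander} shows that $T^*(\log\Lambda)T$ has symbol $\log|D\Phi(x)^{-\top}\xi|$ up to order $-\frac12$. So $B(\Phi)$ differs by a compact operator from a classical operator of order zero with the stated symbol. The general case of (iv) follows from (iii).
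\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We denote the horizontal and vertical shears by
\[
\Sigma^1_\alpha(x)=(x_1+\alpha\sin x_2,\,x_2),\qquad\Sigma^2_\alpha(x)=(x_1,\,x_2+\alpha\sin x_1).
\]
By a \emph{polynomial field} we mean a mean-free, divergence-free trigonometric polynomial. If $\phi$ is such a field and $\eps$ is small, every $H^1$ neighbourhood of $\eps\phi$ has positive $\mathcal N$-measure. Indeed, $p$ is positive near zero, and the high modes are uniformly small in $H^1$. In particular $0$ and $\eps\phi$ belong to $\supp\cL_0$.

\subsection{Regeneration of the homogeneous chain}

In this and the next subsection, $\cL=\cL_0$ and $z_n=(1,v_n)\in\cX_1$. Thus $v_{n+1}=S(v_n)+\eta_{n+1}$, where $S$ is the time-one map of the homogeneous equations.

\begin{lemma}\label{lem:regen}
The chain on $\cX_1$ has a unique stationary measure $\mu$, and its law converges to $\mu$ exponentially fast in total variation, uniformly in $v_0$. It can be realized together with random times $1\le\tau_0<\tau_1<\cdots$ such that:
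\begin{enumerate}[label=(\roman*)]
\item $\E\tau_0$ is bounded uniformly in $v_0$.
\item The blocks $(v_n)_{\tau_{i-1}\le n<\tau_i}$, $i\ge1$, are i.i.d.\ and independent of $(v_n)_{n<\tau_0}$. They have finite mean length, and their law is translation-invariant and does not depend on $v_0$.
\item Let $F_i=\Phi^{\tau_i}\circ(\Phi^{\tau_{i-1}})^{-1}$. The support of the law of $F_1$ in $\mathcal G$ contains $\Sigma^1_\alpha$ and $\Sigma_\alpha^2$ for all small $|\alpha|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal C=\{v:\norm{\nabla v}_2\le r\}$ with $r$ small. By Lemma \ref{lem:analytic}, for $v\in\mathcal C$,
\[
|\widehat{S(v)}_k|\le2re^{-\nu|k|/2}=:a_kb_k .
\]
By Definition \ref{def:nondeg}(i), $\sum a_k\le Cr$. Since $p$ is nonincreasing, the density of $b_k^{-1}\widehat{S(v)}_k+\xi_k$ at $y\in\mathbb C$ is at least $p(|y|+a_k)$. This lower bound does not depend on $v$, and its mass satisfies
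\[
m_k=2\pi\int_0^1p(s)(s-a_k)_+\dd s\ge1-2\pi\norm p_\infty a_k .
\]
For small $r$, the product $m=\prod m_k$ is positive. Let $\lambda$ be the law under which the $\hat v_k/b_k$ are independent with densities $p(|y|+a_k)/m_k$. Then the transition kernel satisfies
\begin{equation}\label{eq:minor}
P(v,\cdot)\ge\beta\lambda\quad\text{for all }v\in\mathcal C,\qquad\beta=\tfrac12\eps_0m .
\end{equation}
The measure $\lambda$ is translation-invariant. Like $\mathcal N$, it charges every $H^1$ neighbourhood of a small multiple of a polynomial field.

The enstrophy identity gives $\norm{\nabla S(v)}_2\le e^{-\nu}\norm{\nabla v}_2$. A long run of small kicks therefore leads into $\mathcal C$. So there are $n_0$ and $q_0>0$ with $P^{n_0}(v,\mathcal C)\ge q_0$ on $\cX_1$. Together with \eqref{eq:minor} this is Doeblin's condition, and the first assertion follows.

Now split the chain in the usual way \cite[Chapter 5]{MT}. If $v_n\in\mathcal C$, toss an independent coin with success probability $\beta$. On success, draw $v_{n+1}$ from $\lambda$ and call $n+1$ a regeneration time. Otherwise, draw $v_{n+1}$ from $(P(v_n,\cdot)-\beta\lambda)/(1-\beta)$. Let $\tau_i$ be the successive regeneration times. Waiting times have uniform geometric tails, and the construction commutes with translations. This gives (i) and (ii).

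With positive probability, a block has length one and consists of a field arbitrarily close to $\eps(\sin x_2,0)$, for any small $\eps$. The solution starting from this field is $\eps e^{-\nu t}(\sin x_2,0)$, and its time-one flow is $\Sigma^1_\alpha$ with $\alpha=\eps(1-e^{-\nu})/\nu$. Vertical shears are treated in the same way. Now (iii) follows from Proposition \ref{prop:phase}(ii).
\end{proof}

\subsection{The commutator estimate}

\begin{lemma}\label{lem:expansion}
There is $n_1$ such that $\E_z\log|D\Phi^{n_1}(x)^{-\top}\xi|\ge2$ for all $z\in\cX_1$, $x\in\T^2$ and $|\xi|=1$.
\end{lemma}

\begin{proof}
Fix $z,x,\xi$. Put $A_n=D\Phi^n(x)^{-\top}$ and $M_i=DF_i(\Phi^{\tau_{i-1}}(x))^{-\top}$, so that
\[
A_{\tau_i}=M_i\cdots M_1A_{\tau_0}.
\]
The map $F_i$ is independent of the past, and its law is invariant under conjugation by translations. Hence the $M_i$ are i.i.d.\ with the law of $DF_1(0)^{-\top}$, and they are independent of $A_{\tau_0}$.

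We have $\log\norm{M_i}\le\ell_0(\tau_i-\tau_{i-1})$, which is integrable. By Lemma \ref{lem:regen}(iii), the support of $M_1$ contains all upper and lower unipotent matrices near the identity. These generate $SL_2(\R)$. Theorem \ref{thm:furst} and the law of large numbers for $\tau_i$ now give
\[
\frac1n\log|A_n\xi|\to\chi>0\quad\text{almost surely},
\]
with $\chi$ independent of $z,x,\xi$. By bounded convergence, the expectations converge as well.

To get uniformity, note that $y_n=(z_n,\Phi^n(x),A_n\xi/|A_n\xi|)$ is a Feller chain on a compact space. Moreover, $\log|A_n\xi|=\sum_{j<n}\varphi(y_j)$ with the continuous function $\varphi(z,x,\xi)=\log|D\Phi_z(x)^{-\top}\xi|$. By the above, $\int\varphi\dd\pi=\chi$ for every stationary measure $\pi$ of this chain. If the lemma failed, then for each $n$ some starting point would give $\E\sum_{j<n}\varphi(y_j)<2$. The corresponding averaged laws would accumulate at a stationary $\pi$ with $\int\varphi\dd\pi\le0$, a contradiction.
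\end{proof}

We abbreviate $T_n=T_{\Phi^n}$. Expectations of operators are understood as quadratic forms.

\begin{lemma}\label{lem:rage}
For every orthogonal projection $\Pi$ of finite rank on $H$,
\[
\lim_{m\to\infty}\ \sup_{z\in\cX_1}\ \Big\lVert\frac1m\sum_{n<m}\E_z\,T_n^*\Pi T_n\Big\rVert=0 .
\]
\end{lemma}

\begin{proof}
The map $\mathcal QK=\E\,T_{F_1}^*KT_{F_1}$ is an average of isometries of the Hilbert space of Hilbert--Schmidt operators on $H$. If $\mathcal QK=K$, strict convexity gives $T_F^*KT_F=K$ for almost every $F$. By continuity, this holds on the whole support of $F_1$. So $K$ commutes with all shears $T_{\Sigma^j_\alpha}$, and $K=0$ by Lemma \ref{lem:shear}. The mean ergodic theorem therefore gives $\frac1m\sum_{i<m}\mathcal Q^iK\to0$ for every Hilbert--Schmidt operator $K$.

We apply this to
\[
K_0=\E\sum_{\tau_0\le n<\tau_1}(T_nT_{\tau_0}^*)^*\,\Pi\,(T_nT_{\tau_0}^*).
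\]
It is Hilbert--Schmidt because $\E(\tau_1-\tau_0)<\infty$, and it does not depend on $z$. All terms $T_n^*\Pi T_n$ are nonnegative and $\tau_m\ge m$. By the independence of the blocks,
\[
0\le\sum_{n<m}\E_z\,T_n^*\Pi T_n\le\E_z\sum_{n<\tau_m}T_n^*\Pi T_n\le\E_z\tau_0+\E_z\,T_{\tau_0}^*\Big(\sum_{i<m}\mathcal Q^iK_0\Big)T_{\tau_0}.
\]
The norm of the right-hand side is $o(m)$, uniformly in $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mourre}]
Let $M(z)=\E_zB(\Phi^{n_1})$. By Proposition \ref{prop:phase} and Lemma \ref{lem:B}, this is a norm-continuous family of self-adjoint elements of $\mathfrak A$. By Lemma \ref{lem:expansion}, $\sigma(M(z))\ge2$. The negative part $K(z)=(M(z)-2)_-\ge0$ thus has symbol zero, so it is compact.

The operators $K(z)$, $z\in\cX_1$, form a norm-compact set. Hence there is a Fourier projection $\Pi$ of finite rank such that $\norm{(1-\Pi)K(z)(1-\Pi)}\le\frac12$ for all $z$. It follows that $K(z)\le1+C\Pi$, and therefore
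\[
M(z)\ge1-C\Pi\qquad\text{for all }z\in\cX_1 .
\]
By Lemma \ref{lem:B}(ii) and the Markov property,
\[
\E_zB(\Phi^{mn_1})=\sum_{j<m}\E_z\,T_{jn_1}^*M(z_{jn_1})T_{jn_1}\ge m-C\sum_{n<mn_1}\E_z\,T_n^*\Pi T_n .
\]
By Lemma \ref{lem:rage}, the right-hand side is at least $m-o(m)$, uniformly in $z$. We take $n_*=mn_1$ with $m$ large.
\end{proof}

\subsection{Stirring an arbitrary density}

\begin{proof}[Proof of Proposition \ref{prop:reach}]
Let $\mathcal B$ be the set of $z_0\in\cX$ such that $\norm{\rho_n-1}_{H^{-1}}\ge\delta$ for all $n\ge0$ and all kicks in $\supp\cL_0$. It is closed, translation-invariant and invariant under $\mathcal S(\cdot,\eta)$ for $\eta\in\supp\cL_0$. Suppose that $\mathcal B\ne\emptyset$, and set
\[
\mathcal R=\{\rho:\ (\rho,0)\in\mathcal B\}.
\]
This set is compact in $H^{-1}$ and translation-invariant. We shall show that $1\in\mathcal R$, which is absurd.

\emph{Step 1: Relaxation.} Consider the unforced solution starting in $\mathcal B$. By \eqref{eq:decay}, $\norm{\partial_t\rho}_{H^{-1}}\le\norm{\rho u}_2$ decays exponentially, so $\rho(t)$ has a limit $\rho(\infty)$ in $H^{-1}$. Since $0\in\supp\cL_0$, the states at integer times lie in $\mathcal B$. Any of their limit points $z'$ lies in $\mathcal B$ and has zero energy. By \eqref{eq:energy} and \eqref{eq:poincare}, $\mathcal S(z',0)=(\rho(\infty),0)$. Hence $\rho(\infty)\in\mathcal R$. In particular, $\mathcal R\ne\emptyset$.

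\emph{Step 2: One small kick.} Fix $\rho\in\mathcal R$. For $h\in L^2(\rho\dd x)$, let $U_h\in H^1_\sigma$ be the solution of
\begin{equation}\label{eq:stokes}
\nu\int\nabla U_h:\nabla\psi=\int\rho\Big(h-\int\rho h\Big)\cdot\psi\quad\text{for all }\psi\in H^1_\sigma,\qquad\int\rho U_h=0 .
\end{equation}
Let $\phi$ be a polynomial field and $\eps>0$ small. The kick $\eps\phi$ takes $(\rho,0)$ to $(\rho,\eps(\phi-\int\rho\phi))\in\mathcal B$. Let $(\rho^\eps,u^\eps)$ be the unforced solution with these data. Then $\rho^\eps(\infty)\in\mathcal R$ by Step 1. We claim that
\begin{equation}\label{eq:tangent}
\rho^\eps(\infty)=\rho-\eps\dive(\rho U_\phi)+o(\eps)\quad\text{in }H^{-1}.
\end{equation}

By \eqref{eq:poincare} and \eqref{eq:decay},
\[
\int_0^\infty\norm{u^\eps}_{H^1}\dd t\le C\eps,\qquad\int_0^\infty\norm{u^\eps}_{H^1}^2\dd t\le C\eps^2 .
\]
Put $U^\eps=\eps^{-1}\int_0^\infty u^\eps\dd t$ and integrate the momentum equation over $(0,\infty)$. We find that $U^\eps$ satisfies the first identity in \eqref{eq:stokes} with $h=\phi$, up to the error
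\[
\eps^{-1}\int_0^\infty\!\!\int\rho^\eps u^\eps\otimes u^\eps:\nabla\psi=O(\eps)\norm{\nabla\psi}_2 .
\]
Thus $\nabla U^\eps\to\nabla U_\phi$ in $L^2$.

Next, $\sup_t\norm{\rho^\eps(t)-\rho}_{H^{-1}}\le C\eps$ and $\norm{\rho^\eps(t)}_2=\norm\rho_2$. Hence
\[
\norm{\rho^\eps(t)-\rho}_2^2=2\langle\rho-\rho^\eps(t),\rho\rangle\to0
\]
uniformly in $t$, and the same holds in $L^4$. Therefore
\[
\eps^{-1}\int_0^\infty\rho^\eps u^\eps\dd t=\rho U^\eps+o(1)\quad\text{in }L^2 .
\]
The left-hand side has mean zero, so $\int\rho U^\eps\to0$. By \eqref{eq:poincare}, $U^\eps\to U_\phi$ in $H^1$. Integrating the mass equation in time now gives \eqref{eq:tangent}.

\emph{Step 3: The displacements are dense.} Let $H_\rho$ be the closure of $H^1_\sigma$ in $L^2(\rho\dd x)$. We claim that the linear space of all fields $U_\phi+c$, with $\phi$ a polynomial field and $c\in\R^2$, is dense in $H_\rho$.

Let $h\in H_\rho$ be orthogonal to this space. Then $\int\rho h=0$, and by \eqref{eq:stokes},
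\[
0=\int\rho h\cdot U_\phi=\nu\int\nabla U_h:\nabla U_\phi=\int\rho\,\phi\cdot U_h .
\]
Polynomial fields and constants span a dense subspace of $H_\rho$, and $U_h\in H_\rho$ is orthogonal to all of them. So $\rho U_h=0$. Then $\nu\norm{\nabla U_h}_2^2=\int\rho h\cdot U_h=0$. By \eqref{eq:stokes}, $h$ is orthogonal to $H^1_\sigma$, so $h=0$ in $H_\rho$.

\emph{Step 4: Invariance under smooth flows.} Let $Z$ be a smooth divergence-free field with flow $\Psi_t$, let $\varrho\in\mathcal R$, and put
\[
g(t)=\operatorname{dist}_{H^{-1}}(\varrho\circ\Psi_t^{-1},\mathcal R).
\]
This function is continuous, and $g(0)=0$. Fix $t\ge0$ and choose $\rho\in\mathcal R$ that attains the distance. Since $\rho\in L^2$,
\[
\rho\circ\Psi_\eps^{-1}=\rho-\eps\dive(\rho Z)+o(\eps)\quad\text{in }H^{-1}.
\]
Translating \eqref{eq:tangent} by $\eps c$, we see that $\mathcal R$ contains elements of the form $\rho-\eps\dive(\rho(U_\phi+c))+o(\eps)$. With Lemma \ref{lem:B}(i) we get
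\[
g(t+\eps)\le e^{\eps\norm{\nabla Z}_\infty}g(t)+\eps\norm{\rho(U_\phi+c-Z)}_2+o(\eps).
\]
Let $\eps\to0$ and then minimize over $\phi$ and $c$, using Step 3. This shows that the upper right Dini derivative of $g$ is at most $\norm{\nabla Z}_\infty g$. Hence $g\equiv0$.

So $\mathcal R$ is invariant under all shears $\Sigma^j_\alpha$ with $\alpha>0$. By Lemma \ref{lem:shear} and closedness, it is invariant under averaging in $x_1$ and under averaging in $x_2$. Doing both gives $1\in\mathcal R$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: Contraction near constant density.} Let $n_*$ be as in Proposition \ref{prop:mourre}. Fix $s\in(0,\frac12]$ with $C_1e^{2n_*\ell_0}s\le1$, and set
\[
V(z)=\norm{\rho-1}_{H^{-s}}^2 .
\]
By interpolation, $V$ is continuous on $\cX$, and it vanishes exactly on $\cX_1$. By Lemma \ref{lem:B}(i), it grows at most by the factor $e^{\ell_0}$ in one step.

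The operator $B(\Phi^{n_*})$ is a norm-continuous function of $(z_0,\eta_1,\dots,\eta_{n_*})$ on a compact set. So $(z,\cL)\mapsto\E^{\cL}_zB(\Phi^{n_*})$ is norm-continuous on $\cX\times\mathscr P(\cK)$. By Proposition \ref{prop:mourre} and compactness, there are $\delta>0$ and a neighbourhood $\mathcal U_1$ of $\cL_0$ such that
\[
\E^\cL_zB(\Phi^{n_*})\ge1\quad\text{whenever }V(z)\le\delta\text{ and }\cL\in\mathcal U_1 .
\]
Given $z$, the vector $\Lambda^{-s}(\rho-1)$ is deterministic. Hence \eqref{eq:transport} and Lemma \ref{lem:B}(i) give
\begin{equation}\label{eq:local}
\E^\cL_zV(z_{n_*})\le(1-s)V(z)\quad\text{if }V(z)\le\delta,\ \cL\in\mathcal U_1 .
\end{equation}

\emph{Step 2: Entering the region of contraction.} Put $\delta'=\frac12e^{-n_*\ell_0}\delta$. The function
\[
(z,\cL)\mapsto\mathbb P^\cL_z\Big(\min_{n\le N}V(z_n)<\delta'\Big)
\]
is lower semicontinuous and nondecreasing in $N$. By Proposition \ref{prop:reach}, for each $z$ it is positive at $(z,\cL_0)$ when $N$ is large. By compactness, there are $N\ge1$, $q>0$ and a neighbourhood $\mathcal U\subset\mathcal U_1$ of $\cL_0$ such that it is at least $q$ on $\cX\times\mathcal U$. Passing to the next multiple of $n_*$, we obtain
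\begin{equation}\label{eq:hit}
\mathbb P^\cL_z\big(V(z_{jn_*})\le\delta/2\text{ for some }j\le N\big)\ge q\quad\text{on }\cX\times\mathcal U .
\end{equation}

\emph{Step 3: Global contraction.} Let $\cL\in\mathcal U$, $z_0\in\cX$ and $W_j=\min\{V(z_{jn_*}),\delta\}$. By \eqref{eq:local} and the Markov property, $(W_j)$ is a supermartingale. If $V(z_0)\le\delta$, then
\[
\E W_N\le\E W_1\le(1-s)W_0 .
\]
If $V(z_0)>\delta$, we stop when $W_j\le\delta/2$. By \eqref{eq:hit},
\[
\E W_N\le(1-q/2)\delta=(1-q/2)W_0 .
\]
We iterate, and use that $V$ is comparable to $\min\{V,\delta\}$ on $\cX$. This gives $\gamma_0>0$ with
\begin{equation}\label{eq:global}
\E\norm{\rho_n-1}_{H^{-s}}^2\le Ce^{-\gamma_0n}\norm{\rho_0-1}_{H^{-s}}^2\qquad\text{for all }z_0\in\cX .
\end{equation}

\emph{Step 4: Proof of (i), (ii) and (iv).} If $z_n\in\cX$ and $t\in[n,n+1]$, then $\norm{\rho(t)-1}_{H^{-1}}^2\le e^{2\ell_0}V(z_n)$. Summing \eqref{eq:global} over $n$ proves \eqref{eq:main} for data in $\cX$ and any $\gamma\le\gamma_0/2$. General data enter $\cX$ by a time $C\log(2+\norm{\sqrt{\rho_0}u_0}_2)$, and $\norm{\rho-1}_{H^{-1}}\le\rho^*$ at all times. This proves (i) once $\gamma$ is small enough.

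If $\pi$ is stationary, then by (i) and dominated convergence,
\[
\int\norm{\rho-1}^2_{H^{-1}}\dd\pi=\int\E_z\norm{\rho_n-1}^2_{H^{-1}}\dd\pi(z)\to0 .
\]
This is (ii).

For (iv), let $\theta=\rho(t)-1$ have total variation $\mathrm{TV}(\theta)$, and put $\theta_r=e^{r^2\Delta}\theta$. For all $r>0$,
\[
\norm{\rho_0-1}_2^2=\norm\theta_2^2\le\norm\theta_\infty\norm{\theta-\theta_r}_1+\norm\theta_{H^{-1}}\norm{\nabla\theta_r}_2\le Cr\,\mathrm{TV}(\theta)+Cr^{-1}\norm\theta_{H^{-1}} .
\]
Optimizing in $r$ gives $\mathrm{TV}(\theta)\ge c\norm{\rho_0-1}_2^4/\norm\theta_{H^{-1}}$, and (iv) follows from (i).

\emph{Step 5: Proof of (iii).} By (ii) and Proposition \ref{prop:phase}(i), every stationary measure is carried by $\cX_1$. By Lemma \ref{lem:regen}, it equals $\delta_1\otimes\mu$.

For the rate, we may assume $z_0\in\cX$, as in Step 4. Put $\bar u_n=u_n-\int u_n$, and note that
\[
\Big|\int u_n\Big|=\Big|\int(1-\rho_n)u_n\Big|\le R\norm{\rho_n-1}_{H^{-1}} .
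\]
Apply Lemma \ref{lem:stab} to the data $z_n$ and $(1,\bar u_n)$. This yields
\[
\norm{\bar u_{n+1}-S(\bar u_n)-\eta_{n+1}}_2\le C\norm{\rho_n-1}_{H^{-1}}^{1/8}.
\]
Fix $m$, and let $v_0=\bar u_m$ and $v_{j+1}=S(v_j)+\eta_{m+j+1}$. These fields are uniformly bounded in $H^1$, and $S$ is Lipschitz in $L^2$ on bounded sets, with some constant $L\ge2$. Hence \eqref{eq:global} gives
\[
\E\norm{u_{m+j}-v_j}_2\le CL^je^{-\gamma_0m/16}.
\]
The chain $(1,v_j)$ enters $\cX_1$ after a bounded time, so Lemma \ref{lem:regen} implies
\[
\Big|\E\,G(v_j)-\int G\dd\mu\Big|\le Ce^{-cj}.
\]
We write $n=m+j$ with $j=\lfloor c'n\rfloor$ and $c'>0$ small. Both errors then decay exponentially in $n$. Decreasing $\gamma$ if necessary, we obtain (iii).
\end{proof}

\appendix

\section{Some technical tools}

The first lemma is the small-data case of the analyticity estimate of Foias and Temam \cite{FT}.

\begin{lemma}\label{lem:analytic}
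There is $c>0$ such that $\norm{\Lambda e^{\nu\Lambda/2}S(v)}_2\le\norm{\nabla v}_2$ for all mean-free $v\in H^1_\sigma$ with $\norm{\nabla v}_2\le c\nu$.
\end{lemma}

\begin{proof}
Let $v(t)$ be the solution and put $w=e^{\nu t\Lambda/2}v(t)$. The triangle inequality for frequencies and Young's convolution inequality give
\[
\norm{e^{\nu t\Lambda/2}(v\cdot\nabla v)}_2\le C\norm{\Lambda^2w}_2\norm{\Lambda w}_2 .
\]
Also $\norm{\Lambda^{3/2}w}_2\le\norm{\Lambda^2w}_2$. Hence, for the Galerkin approximations,
\[
\frac12\frac{\mathrm d}{\mathrm dt}\norm{\Lambda w}_2^2+\Big(\frac\nu2-C\norm{\Lambda w}_2\Big)\norm{\Lambda^2w}_2^2\le0 .
\]
So $\norm{\Lambda w}_2$ is nonincreasing if it is initially below $\nu/(2C)$. The bound passes to the limit.
\end{proof}

\begin{lemma}\label{lem:shear}
Let $\Pi_j$ denote averaging in $x_j$. Then $T_{\Sigma^j_\alpha}\to\Pi_j$ weakly on $L^2$ as $\alpha\to\infty$. A compact operator on $H$ that commutes with all $T_{\Sigma^j_\alpha}$ is zero.
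\end{lemma}

\begin{proof}
On functions of the form $e^{ik_1x_1}g(x_2)$, the operator $T_{\Sigma^1_\alpha}$ is multiplication by $e^{-ik_1\alpha\sin x_2}$. For $k_1\ne0$ this factor tends weakly-$*$ to zero, by the Riemann--Lebesgue lemma. The case $j=2$ is symmetric.

If $K$ is compact and commutes with the shears, then
\[
\norm{Kg}_2=\norm{KT_{\Sigma^j_\alpha}g}_2\to\norm{K\Pi_jg}_2 .
\]
So $K$ vanishes on $\ker\Pi_j$, that is, $K=K\Pi_j$. Hence $K=K\Pi_2\Pi_1$, which is zero on $H$.
\end{proof}

We also use the following two classical results.

\begin{theorem}[Furstenberg \cite{Furstenberg}, see also {\cite[Part A]{BL}}]\label{thm:furst}
Let $M_1,M_2,\dots$ be i.i.d.\ in $SL_2(\R)$ with $\E\log\norm{M_1}<\infty$, and assume that the support of their law generates $SL_2(\R)$. Then there is $\chi_1>0$ such that, for every $\xi\ne0$, almost surely $\frac1i\log|M_i\cdots M_1\xi|\to\chi_1$.
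\end{theorem}

\begin{theorem}[The symbol map, see \cite{Seeley}]\label{thm:symbol}
The norm closure $\mathfrak A$ of the classical pseudodifferential operators of order zero on $L^2(\T^2)$ is a $C^*$-algebra that contains the compact operators. The principal symbol extends to a $*$-homomorphism $\sigma\colon\mathfrak A\to C(\T^2\times\mathbb S^1)$, whose kernel consists exactly of the compact operators.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{BBP1} J. Bedrossian, A. Blumenthal and S. Punshon-Smith. Lagrangian chaos and scalar advection in stochastic fluid mechanics. \emph{J. Eur. Math. Soc.} 24, 2022.

\bibitem{BBP2} J. Bedrossian, A. Blumenthal and S. Punshon-Smith. Almost-sure exponential mixing of passive scalars by the stochastic Navier--Stokes equations. \emph{Ann. Probab.} 50, 2022.

\bibitem{BFP} J. Bedrossian, P. Flynn and S. Punshon-Smith. Negative regularity mixing for random volume preserving diffeomorphisms. Preprint, 2024.

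\bibitem{BCG} A. Blumenthal, M. Coti Zelati and R. Gvalani. Exponential mixing for random dynamical systems and an example of Pierrehumbert. \emph{Ann. Probab.} 51, 2023.

\bibitem{BL} P. Bougerol and J. Lacroix. \emph{Products of Random Matrices with Applications to Schr\"odinger Operators}. Birkh\"auser, 1985.

\bibitem{Brezis} H. Brezis. On a characterization of flow-invariant sets. \emph{Comm. Pure Appl. Math.} 23, 1970.

\bibitem{CWW} R. M. Chen, D. Wang and H. Wang. Martingale solutions for the three-dimensional stochastic nonhomogeneous incompressible Navier--Stokes equations driven by L\'evy processes. \emph{J. Funct. Anal.} 276, 2019.

\bibitem{CKRZ} P. Constantin, A. Kiselev, L. Ryzhik and A. Zlato\v s. Diffusion and mixing in fluid flow. \emph{Ann. of Math.} 168, 2008.

\bibitem{CR} W. Cooperman and K. Rowan. Exponential scalar mixing for the 2D Navier--Stokes equations with degenerate stochastic forcing. Preprint, 2024.

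\bibitem{CDG} M. Coti Zelati, T. Drivas and R. Gvalani. Mixing by statistically self-similar Gaussian random fields. \emph{J. Stat. Phys.} 191, 2024.

\bibitem{CSV} T. Crin-Barat, S. \v Skondri\'c and A. Violini. Relative energy method for weak-strong uniqueness of the inhomogeneous Navier--Stokes equations far from vacuum. Preprint, 2024.

\bibitem{DM} R. Danchin and P. B. Mucha. The incompressible Navier--Stokes equations in vacuum. \emph{Comm. Pure Appl. Math.} 72, 2019.

\bibitem{DD} J. DeWitt and D. Dolgopyat. Conservative coexpanding on average diffeomorphisms. Preprint, 2025.

\bibitem{DKK} D. Dolgopyat, V. Kaloshin and L. Koralov. Sample path properties of the stochastic flows. \emph{Ann. Probab.} 32, 2004.

\bibitem{FT} C. Foias and R. Temam. Gevrey class regularity for the solutions of the Navier--Stokes equations. \emph{J. Funct. Anal.} 87, 1989.

\bibitem{Furstenberg} H. Furstenberg. Noncommuting random products. \emph{Trans. Amer. Math. Soc.} 108, 1963.

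\bibitem{HM} M. Hairer and J. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164, 2006.

\bibitem{HSWZ} T. Hao, F. Shao, D. Wei and Z. Zhang. Global well-posedness of inhomogeneous Navier--Stokes equations with bounded density. Preprint, 2024.

\bibitem{Hormander} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

\bibitem{KS} S. Kuksin and A. Shirikyan. \emph{Mathematics of Two-Dimensional Turbulence}. Cambridge University Press, 2012.

\bibitem{Leger} F. L\'eger. A new approach to bounds on mixing. \emph{Math. Models Methods Appl. Sci.} 28, 2018.

\bibitem{Lions} P.-L. Lions. \emph{Mathematical Topics in Fluid Mechanics, Vol.~1}. Oxford University Press, 1996.

\bibitem{MT} S. Meyn and R. Tweedie. \emph{Markov Chains and Stochastic Stability}. Cambridge University Press, second edition, 2009.

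\bibitem{Mourre} E. Mourre. Absence of singular continuous spectrum for certain self-adjoint operators. \emph{Comm. Math. Phys.} 78, 1981.

\bibitem{Seeley} R. Seeley. Integro-differential operators on vector bundles. \emph{Trans. Amer. Math. Soc.} 117, 1965.

\bibitem{Sk} S. \v Skondri\'c. Inhomogeneous 2D Navier--Stokes equations: Existence, uniqueness, stability, continuity in time and energy conservation of weak solutions. Preprint, 2025.

\bibitem{SV} S. \v Skondri\'c and A. Violini. On Lions' density patch problem at a critical level of regularity. arXiv:2604.16017.

\bibitem{Vi} A. Violini. $L^2(\R^2)$ well-posedness and logarithmic Lipschitz regularity for the density patch problem. arXiv:2607.10676.

\end{thebibliography}

\end{document}
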